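\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator*{\esssup}{ess\,sup}
\numberwithin{equation}{section}

\title[Irrelevance criterion and the random-cluster model]{A criterion for the irrelevance of noisy observations, with application to the planar random-cluster model}
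\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Conditioning the critical planar random-cluster model on noisy observations of its edges produces a random-bond model. We prove the Harris criterion for this disorder. If $1<q<2$, observing every edge with a small fixed strength leaves the scaling limit unchanged. If $2<q\le 4$, conditional crossing probabilities do not concentrate, and we find the exponent of the strength at which this begins.
\end{abstract}
\maketitle

\section{Introduction}

This paper gives a criterion for a critical lattice model to keep its scaling limit when one conditions on a little information about each of its variables. Let $\omega$ be a sample of the critical random-cluster measure $\phi$ on $\Z^2$ with cluster weight $q\in(1,4]$, and set $\eta_e:=2\omega_e-1$. An \emph{observation scheme} is a family $(\rho_e)$ of centred probability measures on $[-1,1]$, indexed by the edges. Given $\omega$, the observations $(\theta_e)$ are independent, and $\theta_e$ has law $(1+u\eta_e)\rho_e(\mathrm du)$. We call
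\[
t_e:=\int u^2\,\rho_e(\mathrm du)
\]
the \emph{strength} at $e$. For example, one may reveal the edge with probability $t_e$, or report its state correctly with probability $(1+\sqrt{t_e})/2$. By Bayes' formula, the law of $\omega$ given $\theta$ is a random-cluster measure with random parameters
\begin{equation}\label{e.bonds}
\frac{p_e}{1-p_e}=\sqrt q\ \frac{1+\theta_e}{1-\theta_e}.
\end{equation}
Disorder of this kind is said to be planted, or to satisfy the Nishimori condition.

Whether weak disorder changes a critical point is predicted by the criterion of Harris \cite{har}. An edge has covariance about $N^{-\iota}$ with a crossing event of size $N$, where
\[
\iota=\frac{3\kappa}{8}-1,\qquad \kappa=\frac{4\pi}{\arccos(-\sqrt q/2)}.
\]
To first order, $N^2$ observations of strength $t$ thus give the conditional probability of this event a variance of order $tN^{2-2\iota}$. Since $\iota>1$ exactly when $q<2$, disorder should be irrelevant for $q<2$ and relevant for $q>2$. For noisy observations, the problem was studied with renormalization group methods by Nahum and Jacobsen~\cite{nj}.

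When $q=1$ the edges are independent, and the prediction amounts to the noise sensitivity of percolation \cite{bks,gps}, which was proved by Fourier analysis. Reconstruction from sparse samples is studied in \cite{gp1,gp2}, mainly for product measures and Ising spins. For $q>1$ and independent couplings, there are general obstructions to irrelevance \cite{ccfs,aw}. In the other direction, the closest work we know of is that of Av\'erous and Mahfouf \cite{am}. They show that critical behaviour persists for disorder much larger than the deterministic critical window, but which still decays as a power of $N$. The second moment method of \cite{csz} stops at $t\approx N^{-1}$, beyond which pairs of neighbouring edges make the $L^2$ norm of the partition function diverge. We are not aware of any result of irrelevance for non-integrable disorder of fixed strength with $q\in(1,2)$.

Our first theorem is such a result. Let $\La_r(e)$ be the box of radius $r$ around an edge $e$. We consider schemes that are weak and at most $s$-dimensional, in the sense that
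\begin{equation}\label{e.weak}
\sum_{f\in\La_r(e)\setminus\{e\}}t_f\le\tau\, r^s\qquad\text{for every $r\ge1$ and every $e$ with $t_e>0$}.
\end{equation}
We write $\Gamma$ for the collection of loops separating the primal and dual clusters of $\omega$.

\begin{thm}\label{t.irrelevant}
Let $q\in(1,4]$, and let $s\in(0,2]$ satisfy $s<2\iota$. There exists $\tau>0$ such that, for any observation schemes satisfying \eqref{e.weak}, possibly depending on $N$, the conditional law of $N^{-1}\Gamma$ given $\theta$ converges in probability to the whole-plane nested $\mathrm{CLE}_\kappa$ as $N\to\infty$.
\end{thm}

When $q<2$ one can take $s=2$. The theorem then allows us to observe every edge of $\Z^2$ with a small fixed strength, or to reveal exactly one edge at each point of $L\Z^2$, for a large fixed $L$.

The first-order computation also gives the right exponent. Let $H_N$ be the event that $\La_N=[-N,N]^2$ is crossed from left to right by an open path. For a scheme of strength $t$ on the edges of $\La_N$ and $0$ elsewhere, set
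\[
V_N:=\Var\big(\P[H_N\mid\theta]\big).
\]
If edges are revealed with probability $t$, this is the covariance of the crossing event before and after resampling all the hidden edges.

\begin{thm}\label{t.exponent}
Let $q\in(1,4]$. There exists $t_0>0$, equal to $1$ if $q\ge2$, such that for every $\eps>0$ one can find $C<\infty$ with
\[
C^{-1}N^{-\eps}\le\frac{V_N}{\min(1,\,tN^{2-2\iota})}\le CN^{\eps}\qquad(N\ge4,\ 0<t\le t_0).
\]
\end{thm}

Above the threshold, the observations are indeed relevant.

\begin{thm}\label{t.relevant}
Let $q\in(2,4]$, $\eps>0$ and $t=t(N)\ge N^{2\iota-2+\eps}$. Then $\liminf_N V_N>0$ if $q<4$, and $\limsup_N V_N>0$ if $q=4$.
\end{thm}

For instance, a random sample of edges starts to be informative about $H_N$ when its size is $N^{8/5+o(1)}$ for $q=3$, and $N^{1+o(1)}$ for $q=4$. For integer $q$, the Edwards--Sokal coupling turns $\theta$ into a noisy measurement of the bond energies of the Potts model.

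Three cases remain open. The couplings \eqref{e.bonds} are weakly correlated, and we prove nothing for independent ones. At the marginal value $q=2$, we obtain irrelevance for $t\le N^{-\eps}$, but not for fixed $t$. For $q<2$, we do not treat strengths larger than~$t_0$.

\smallskip

The method has a parallel in the work of Furlan and Mourrat \cite{fm} on the Ising magnetization field. They reduce the control of a random distribution to moment bounds on its wavelet coefficients, one dyadic scale and one position at a time. They then obtain these bounds by the ``pin and sum'' argument of \cite{abd}, in which each point is enclosed in a box carrying the worst boundary condition. We use a similar decomposition and pinning for observables in place of distributions. The multiresolution analysis now consists of the functions that see a box only through the connections it induces on its boundary, and the boxes are pinned under the conditional measure.

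One new difficulty arises. In \cite{fm} the pinned quantity is bounded by Onsager's estimate, while nothing is known beforehand about ours. We bound it by induction on scales, in the spirit of Kesten's stability argument \cite{kes}: its decay across an annulus is controlled by finitely many test functions, and these are controlled by the criterion at smaller scales. On the unconditioned model, we use the estimates of \cite{dst,dm,dkkmo} and two recent sets of results. These are the value of $\iota$ \cite{lwz,pei,chen} and, only to identify the limit in Theorem~\ref{t.irrelevant}, the convergence of the loops \cite{oai1,oai2,adhlm}.

\smallskip

Section~\ref{s.crit} proves the general criterion, Theorem~\ref{t.crit}. In Section~\ref{s.rc}, we recall what is needed about the random-cluster model, run the induction in Proposition~\ref{p.main}, and deduce the three theorems. Appendix~\ref{a.crossing} estimates the coefficients of the event~$H_N$.

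\section{Irrelevance criterion}\label{s.crit}

We write $x_e$ for the lower left endpoint of the edge $e$, and $\La_r(e)$ for the subgraph of $\Z^2$ induced by $x_e+[-r,r]^2$, often identified with its set of edges. A \emph{dyadic} number is an element of $\{1,2,4,\ldots\}$; the letters $m$ and $M$ always denote dyadic numbers. The joint law of $(\omega,\theta)$ is $\P$, and $\|\cdot\|_2$ is the norm of $L^2(\P)$.

In this section, $\phi$ is any probability measure on edge configurations for which there are functions $\zeta_{e,m}$ of the configuration in $\La_m(e)$, and constants $c,C\in(0,\infty)$, with the following properties.
\begin{itemize}
\item[(M1)] $\zeta_{e,2m}$ is a function of $\zeta_{e,m}$ and of the edges of $\La_{2m}(e)\setminus\La_m(e)$.
\item[(M2)] Given $\zeta_{e,m}$, the configurations inside and outside $\La_m(e)$ are independent.
\item[(M3)] Given all the other edges, the mean of $\eta_e$ lies in $[-1+c,1-c]$.
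\item[(M4)] $\phi[fg]\le C\phi[f]\phi[g]$ whenever $f\ge0$ depends on the edges of $\La_m(e)$ and $g\ge0$ on those outside $\La_{4m}(e)$.
\end{itemize}
For a finite set of edges $S$, the law of $\omega$ given $(\theta_e)_{e\in S}$ is
\begin{equation}\label{e.post}
\mu_S[F]=\frac{\phi\big[F\prod_{e\in S}(1+\theta_e\eta_e)\big]}{\phi\big[\prod_{e\in S}(1+\theta_e\eta_e)\big]}.
\end{equation}

\begin{rem}\label{r.soft}
By martingale convergence, $\Var(\E[F\mid\theta])=\sup_S\Var(\mu_S[F])$ for bounded $F$. The denominator in \eqref{e.post} is the density of $(\theta_e)_{e\in S}$ with respect to $\bigotimes\rho_e$, and it is positive on $[-1,1]^S$ by (M3). Hence, if each $\rho_e$ is replaced by its image under $u\mapsto\lambda u$, then $\Var(\mu_S[F])$ is continuous as $\lambda\uparrow1$. This replacement preserves \eqref{e.weak}. When proving upper bounds, we therefore assume that $S$ is finite and that $|\theta_e|<1$, so that $\mu_S$ is equivalent to $\phi$.
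\end{rem}

Since its density is a product, $\mu_S$ inherits (M2), and it satisfies (M3) for $e\notin S$. Let $\G_{e,m}$ be the $\sigma$-algebra generated by $\zeta_{e,m}$ and the edges outside $\La_m(e)$. By (M1), it decreases with $m$. The spaces $L^2(\G_{e,m})$ play the role of a multiresolution analysis, and the following quantities that of wavelet coefficients.

\begin{defi}[coefficients]
For a bounded observable $F$, let $w_{e,m}F(\omega)$ be the maximum of $|F(\omega')-F(\omega'')|$ over the pairs $\omega',\omega''$ that agree with $\omega$ outside $\La_m(e)$ and satisfy $\zeta_{e,m}(\omega')=\zeta_{e,m}(\omega'')$. This is a function of the edges outside $\La_m(e)$.
\end{defi}

\begin{defi}[pinned influence]
Given $S$, let $h_{e,m}:=\mu_S[\eta_e\mid\zeta_{e,m}]$ and
\[
D_{e,m}:=\min_{z\in\R}\ \esssup\ \mu_S\big[\,|h_{e,m}-z|\ \big|\ \text{edges outside }\La_m(e)\big].
\]
We let $d(m)$ be the supremum of $\|D_{e,m}\|_2$ over all finite $S$ and all $e$ with $t_e>0$. At the scales $1/2$ and $1/4$, both $D$ and $d$ are set equal to $1$.
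\end{defi}

The variable $D_{e,m}$ takes values in $[0,1]$ and depends only on the observations in $S\cap\La_m(e)$. By (M2), $h_{e,m}=\mu_S[\eta_e\mid\G_{e,m}]$. Jensen's inequality thus shows that $D_{e,m}$ is non-increasing in $m$.

\begin{prop}[pinning an edge]\label{p.pin}
If $F$ takes values in $[0,1]$, then for every $M$,
\[
|\Cov_{\mu_S}(F,\eta_e)|\le D_{e,M}+\sum_{m\le M}D_{e,m/2}\ \mu_S[w_{e,m}F].
\]
\end{prop}

\begin{proof}
Set $F_m:=\mu_S[F\mid\G_{e,m}]$ and $F_{1/2}:=F$, so that
\[
F-\mu_S[F]=(F_M-\mu_S[F])+\sum_{m\le M}(F_{m/2}-F_m).
\]
Both $F_{m/2}(\omega)$ and $F_m(\omega)$ are averages of $F$ over configurations that agree with $\omega$ outside $\La_m(e)$ and have the same $\zeta_{e,m}$ as $\omega$. Hence $|F_{m/2}-F_m|\le w_{e,m}F$, which settles the term $m=1$. For $m\ge2$, the difference is centred and $\G_{e,m/2}$-measurable, so for every $z$,
\[
\big|\mu_S[(F_{m/2}-F_m)\eta_e]\big|\le\mu_S\big[w_{e,m}F\ |h_{e,m/2}-z|\big].
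\]
We condition on the edges outside $\La_{m/2}(e)$ and optimize over $z$. The first term is treated in the same way, using $|F_M-\mu_S[F]|\le1$.
\end{proof}

\begin{thm}[Irrelevance criterion]\label{t.crit}
There exists $C<\infty$, depending only on the constants in \textup{(M3)} and \textup{(M4)}, such that for every $F$ with values in $[0,1]$, every finite $S$ and every choice of dyadic numbers $(M_e)$,
\begin{equation}\label{e.crit}
\Var(\mu_S[F])\le C\sum_{e\in S}t_e\Big(d(M_e)+\sum_{m\le M_e}d(m/4)\,\|w_{e,m}F\|_2\Big)^2.
\end{equation}
In particular, let $0<\gamma<\beta$ and $B,B'\ge1$. If $d(m)\le Bm^{-\gamma}$ and $\|w_{e,m}F\|_2\le B'(m/M_e)^\beta$ for all $e\in S$ and $m\le M_e$, then
\begin{equation}\label{e.crit2}
\Var(\mu_S[F])\le C_{\beta,\gamma}\,(BB')^2\sum_{e\in S}t_e\,M_e^{-2\gamma}.
\end{equation}
\end{thm}

\begin{proof}
We add the observations one at a time, as in a localization scheme \cite{ce}. Let $e\notin T$ and $y:=\mu_T[\eta_e]$. Given the observations in $T$, the law of $\theta_e$ is $(1+uy)\rho_e(\mathrm du)$, and
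\[
\mu_{T\cup\{e\}}[F]-\mu_T[F]=\frac{\theta_e}{1+\theta_ey}\,\Cov_{\mu_T}(F,\eta_e).
\]
Since $|y|\le1-c$, this martingale increment has second moment at most $c^{-1}t_e\|\Cov_{\mu_T}(F,\eta_e)\|_2^2$. We bound the covariance with Proposition~\ref{p.pin}. As $\mu_T$ is the conditional law of $\omega$ given the observations in $T$,
\[
\E\big[D_{e,m/2}^2\ \mu_T[w_{e,m}F]^2\big]\le\E\big[D_{e,m/4}^2\,(w_{e,m}F)^2\big]\le C\,d(m/4)^2\,\|w_{e,m}F\|_2^2.
\]
The last step is trivial for $m<4$. Otherwise it follows from (M4), because $\E[D_{e,m/4}^2\mid\omega]$ depends only on the edges of $\La_{m/4}(e)$. The triangle inequality and the orthogonality of the increments give \eqref{e.crit}. Summing a geometric series gives \eqref{e.crit2}.
\end{proof}

\section{Application to the critical random-cluster model}\label{s.rc}

From now on, $q\in(1,4]$ is fixed and $\phi$ is the critical random-cluster measure on $\Z^2$. Constants may depend on $q$.

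\subsection{Background on the model}

On a finite graph with edge weights $v_e>0$, the random-cluster measure with boundary condition $\xi$ is proportional to $\prod v_e^{\omega_e}q^{k(\omega;\xi)}$. Here $\xi$ is a partition of the boundary, and $k(\omega;\xi)$ counts the clusters after the vertices of each block have been identified. The free and wired conditions are denoted by $0$ and $1$. For arbitrary weights, these measures satisfy the FKG inequality, increase with $\xi$, and have the domain Markov property \cite{grim}. The measure $\phi$ has $v_e=\sqrt q$, and $\mu_S$ has the weights \eqref{e.bonds} on $S$. Given the edges outside $\La_r$, the law of the inside under $\mu=\mu_S$ is a finite-volume measure, which we write $\mu_r^\xi$. Boundary conditions on a box are understood to be those which arise in this way with positive probability.

We take for $\zeta_{e,m}$ the partition of $\partial\La_m(e)$ induced by the open edges of $\La_m(e)$. Properties (M1) and (M3) are clear. Property (M2) holds because $k(\omega;\xi)$ is the number of clusters avoiding the boundary, plus a function of $\zeta_{e,m}$ and $\xi$.

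For integers $a<b$, let $A(a,b)$ be the set of edges of $\La_b$ that are not in $\La_a$. We use three events for the configuration restricted to $A(a,b)$:
\begin{itemize}
\item $O^+(a,b)$, that some open circuit surrounds the origin;
\item $O^-(a,b)$, that no cluster joins $\partial\La_a$ to $\partial\La_b$, or equivalently that some dual circuit separates them;
\item $\A(a,b)$, that two distinct clusters join $\partial\La_a$ to $\partial\La_b$.
\end{itemize}
The \emph{mixing rate} of \cite{dm} is $\Delta(R):=\phi^1_R[\omega_e]-\phi^0_R[\omega_e]$, for $e$ incident to the origin. We set $\Delta(r,R):=\Delta(R)/\Delta(r)$, which agrees up to constants with the quantity of the same name in \cite{dm}.

\begin{lem}\label{l.inputs}
There exist $c_0,c_1\in(0,1)$ and $c,C\in(0,\infty)$ such that the following holds for $1\le r<R$.
\begin{enumerate}
\item Given the edges outside $A(2r,3r)$, each of $O^\pm(2r,3r)$ has probability at least $c_1$. Moreover, $\phi[\La_r\leftrightarrow\partial\La_R]\le C(r/R)^{2c_0}$.
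\item $c(r/R)^2\le\Delta(r,R)\le1$.
\item If $R\ge4r$, $f\ge0$ depends on the edges of $\La_r$ and $g\ge0$ on those outside $\La_R$, then $|\phi[fg]-\phi[f]\phi[g]|\le C\Delta(r,R)\,\phi[f]\phi[g]$.
\item $\phi[\A(r,R)]\le C(r/R)^{c_0}\Delta(r,R)$.
\item $\Cov_\phi(\1_{H_R},\eta_e)\ge c\Delta(R)$ for every $e\in\La_{R/2}$.
\end{enumerate}
\end{lem}

Part (1) is the crossing estimate of \cite{dst}. The other parts are \cite[Theorem~1.6 and Proposition~1.8]{dm}, combined for (4) with the quasi-multiplicativity of the four-arm probability. Part (3) implies (M4). By (2), multiplying an argument of $\Delta$ by a constant changes its value by a bounded factor, a fact we use without comment.

Liu, Wu and Zhuang \cite{lwz} computed the exponent of $\Delta$ assuming convergence to $\mathrm{CLE}$. The following form is due to Pei \cite{pei} for $q<4$, using the convergence of the loops recalled below, and to Chen et al.\ \cite{chen} for $q=4$.

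\begin{thm}\label{t.iota}
We have $\Delta(R)=R^{-\iota+o(1)}$. If $q<4$, then $\Delta(r,R)=(r/R)^{\iota+o(1)}$ as $R/r\to\infty$, uniformly in $r$.
\end{thm}

We measure loops with the spherical metric, and compare them in the uniform distance up to reparametrization. For $\delta\ge0$, let $\mathsf d_\delta(\Gamma,\Gamma')$ be the infimum of those $\eps$ for which there is a partial matching of $\Gamma$ and $\Gamma'$ such that matched loops are within distance $\eps$, and unmatched loops have diameter at most $\delta+2\eps$. Composing matchings shows that $\mathsf d_\delta$ is a pseudometric, and $\mathsf d_\delta\le\mathsf d_0\le\mathsf d_\delta+\delta$. We give loop collections the separable topology of $\mathsf d_0$.

\begin{thm}[\cite{oai1,oai2}; see also \cite{adhlm} for $q=4$]\label{t.cle}
Under $\phi$, the collection $N^{-1}\Gamma$ converges in law to the whole-plane nested $\mathrm{CLE}_\kappa$.
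\end{thm}

\subsection{Reduction to finitely many test functions}

In this subsection, $S$ and $\theta$ are fixed and $\mu=\mu_S$. Let $Z(\zeta,\xi)$ be the partition function of $A(a,b)$ with the partitions $\zeta$ on $\partial\La_a$ and $\xi$ on $\partial\La_b$. Define
\[
X(a,b):=\frac{Z(1,1)Z(0,0)}{Z(1,0)Z(0,1)},\qquad\Pi(a,b):=\max_{\xi,\alpha}\ \mu_b^\xi\big[\A(a,b)\ \big|\ \omega=\alpha\text{ on }\La_a\big].
\]
Both quantities depend only on the weights in $A(a,b)$.

\begin{lem}\label{l.density}
For all $\xi,\xi'$, the marginals of $\mu_b^\xi$ and $\mu_b^{\xi'}$ on $\La_a$ have a ratio between $X(a,b)^{-2}$ and $X(a,b)^2$.
\end{lem}

\begin{proof}
If $\xi\le\xi'$, then $Z(\zeta,\xi')/Z(\zeta,\xi)$ is the mean of $q^{k(\omega;\zeta,\xi')-k(\omega;\zeta,\xi)}$ under the measure on the annulus with boundary conditions $(\zeta,\xi)$. This function increases with $\omega$ and $\zeta$, and the measure increases with $\zeta$. So the ratio increases with $\zeta$, and consequently
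\[
1\le\frac{Z(\zeta,\xi)Z(0,0)}{Z(\zeta,0)Z(0,\xi)}\le X(a,b)
\]
for all $\zeta,\xi$. For arbitrary $\xi,\xi'$, the function $\zeta\mapsto Z(\zeta,\xi)/Z(\zeta,\xi')$ therefore varies by a factor of at most $X(a,b)^2$. The ratio of the two marginals is proportional to this function, and has mean $1$ under $\mu_b^{\xi'}$.
\end{proof}

For $b\ge4a$ and $Q\in\{O^+,O^-,\A\}$, consider the averaged event
\[
\ov Q(a,b):=\frac1a\sum_{j=0}^{a-1}\1_{Q(a+j,\,b-j)}.
\]
For dyadic $a,b$ with $b\ge64a$ and signs $\sigma,\sigma'$, set $F^{\sigma\sigma'}_{a,b}:=\ov{O^\sigma}(a,4a)\,\ov{O^{\sigma'}}(b/4,b)$. The next lemma is a version of the usual screening argument for ratio mixing; compare \cite{dm} and \cite[Section~2]{oai1}.

\begin{lem}\label{l.circuits}
For dyadic $a,b$ with $b\ge64a$,
\[
X(a,b)\le\frac{\mu[F^{++}_{a,b}]\,\mu[F^{--}_{a,b}]}{\mu[F^{+-}_{a,b}]\,\mu[F^{-+}_{a,b}]}.
\]
\end{lem}

\begin{proof}
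For pairs of events $I=(I^+,I^-)$ and $J=(J^+,J^-)$, write
\[
\mathsf R(I,J):=\frac{\mu[I^+\cap J^+]\,\mu[I^-\cap J^-]}{\mu[I^+\cap J^-]\,\mu[I^-\cap J^+]}.
\]
Let $I_0^+$ and $I_0^-$ be the events that all the edges of $\La_a$ are open, respectively closed. Define $J_0^\pm$ in the same way with $A(b,b+1)$. Then $\mathsf R(I_0,J_0)=X(a,b)$.

Split each event in the average $\ov{O^\pm}(a,4a)$ according to the innermost circuit that realizes it, and each event in $\ov{O^\pm}(b/4,b)$ according to the outermost one. Choose one piece of each of the four kinds, and call them $U^\pm$ and $W^\pm$. It is enough to prove that $\mathsf R(U,W)\ge X(a,b)$, since we can then clear denominators and sum over the four pieces.

Let $I^+$ be the event that all the edges on or inside the circuit of $U^+$ are open. Let $I^-$ be the event that all the edges crossed by or inside the dual circuit of $U^-$ are closed. Define $J^\pm$ likewise from $W^\pm$, with the edges of $\La_{b+1}$ outside the circuit in place of those inside. Conditioning on $U^\pm$ or on $I^\pm$ gives the same law beyond the circuit, and similarly for $W^\pm$ and $J^\pm$. Hence $\mathsf R(U,W)=\mathsf R(I,J)$.

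We have $I^+\subseteq I_0^+$, and the FKG inequality for $\mu[\,\cdot\mid I_0^+]$ gives
\[
\mu[I^+\mid I_0^+\cap J^+]\ge\mu[I^+\mid I_0^+\cap J^-].
\]
The reverse inequality holds for $I^-\subseteq I_0^-$. Thus $\mathsf R(I,J)\ge\mathsf R(I_0,J)$. Exchanging the roles of $I$ and $J$, we get $\mathsf R(I_0,J)\ge\mathsf R(I_0,J_0)$.
\end{proof}

\begin{defi}[good annulus]
Let $r<R$ be dyadic. The \emph{test functions} of $A(r,R)$ are the $F_{a,b}^{\sigma\sigma'}$ with $b\ge64a$ and the $\ov\A(a,b)$ with $b\ge4a$, for dyadic $a,b\in[r,R]$. The annulus is \emph{good} if each of its test functions $F$ satisfies
\[
\big|\mu_{S\cap A(r,R)}[F]-\phi[F]\big|\le\tfrac12c_1^2\,(r/R)^3.
\]
The definition extends by translation to annuli around an edge $e$.
\end{defi}

Goodness depends only on the observations in the annulus.

\begin{prop}[contraction]\label{p.contract}
There exists $C_1<\infty$, depending only on $q$, such that if the annulus $A(r,R)$ around $e$ is good, then
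\[
D_{e,R}\le C_1\,\Delta(r,R)\,D_{e,r}.
\]
\end{prop}

\begin{proof}
We may assume that $x_e=0$. Below, $a$ and $b$ are dyadic numbers in $[r,R]$.

\smallskip

\emph{Step 1.} We show that
\begin{align}
X(a,b)&\le1+C\Delta(a,b)&&(b\ge64a),\label{e.X}\\
\Pi(a,b)&\le C(a/b)^{c_0}\Delta(a,b)&&(b>a).\label{e.Pi}
\end{align}
For this purpose we can replace $\mu$ by $\mu':=\mu_{S\cap A(r,R)}$, which has the same weights in the annulus. By parts (1)--(3) of Lemma~\ref{l.inputs} and goodness,
\[
\mu'[F^{\sigma\sigma'}_{a,b}]\ge\tfrac12c_1^2,\qquad\Big|\mu'[F^{\sigma\sigma'}_{a,b}]-\phi\big[\ov{O^\sigma}(a,4a)\big]\,\phi\big[\ov{O^{\sigma'}}(b/4,b)\big]\Big|\le C\Delta(a,b).
\]
The numerator and denominator in Lemma~\ref{l.circuits} thus differ by at most $C\Delta(a,b)$, and \eqref{e.X} follows.

The bound \eqref{e.Pi} is trivial if $b<2^{16}a$. Otherwise, the function $G:=\ov\A(64a,b/64)$ satisfies $\1_{\A(a,b)}\le G\le\1_{\A(128a,\,b/128)}$. We apply Lemma~\ref{l.density} across $A(a,64a)$ to remove the conditioning on $\La_a$, and then across $A(b/64,b)$ to remove $\xi$. This gives
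\[
\Pi(a,b)\le X(a,64a)^2\,X(b/64,b)^2\,\mu'[G].
\]
We conclude with \eqref{e.X}, goodness, and parts (2) and (4) of Lemma~\ref{l.inputs}.

\smallskip

\emph{Step 2.} Let $D:=D_{e,r}$, let $z$ attain the minimum defining it, and set $h:=h_{e,r}-z$. Then $\mu_a^\xi[|h|]\le D$ for all $a$ and $\xi$. Moreover,
\begin{equation}\label{e.mean}
\big|\mu_a^\xi[h]-\mu_a^{\xi'}[h]\big|\le C\Delta(r,a)\,D.
\end{equation}
This is trivial if $a<64r$, and follows from Lemma~\ref{l.density} and \eqref{e.X} otherwise.

Fix $\xi$, and write $\nu:=\mu_R^\xi$ and $\hat h:=h-\nu[h]$. Since $\nu[h\mid\zeta_{e,R}]=h_{e,R}-z$, there is a function $g$ of $\zeta_{e,R}$ with $|g|\le1$ such that
\[
\nu\big[|h_{e,R}-z-\nu[h]|\big]=\nu[\hat hg].
\]
Let $g_a$ be the value of $g$ after all the edges of $\La_a$ have been closed. The function $g_R$ is constant, so
\[
\nu[\hat hg]=\nu[\hat h(g-g_r)]+\sum_{r\le a<R}\nu[\hat h(g_a-g_{2a})].
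\]
If at most one cluster crosses $A(a,R)$, then $\zeta_{e,R}$ does not depend on the edges of $\La_a$. Hence $g-g_r$ vanishes outside $\A(r,R)$. Conditioning on the edges outside $\La_r$, we bound the first term by $4D\,\Pi(r,R)$.

Similarly, $g_a-g_{2a}$ vanishes outside $\A(2a,R)$ if $2a<R$, and it depends only on the edges outside $\La_a$. Given these edges, the mean of $\hat h$ is at most $C\Delta(r,a)D$ in absolute value, by \eqref{e.mean}. With \eqref{e.Pi}, we obtain
\[
\nu[\hat hg]\le CD\sum_{r\le a<R}\Delta(r,a)\,(a/R)^{c_0}\Delta(a,R)\le C\Delta(r,R)\,D.
\]
Finally, \eqref{e.mean} with $a=R$ allows us to replace $\nu[h]$ by $\mu_R^0[h]$, which does not depend on $\xi$.
\end{proof}

The purpose of averaging the events is to make their coefficients small.

\begin{lem}\label{l.tests}
Every test function $F$ of $A(r,R)$ satisfies $\|w_{e,m}F\|_2\le C(m/r)^{1+c_0}$ for all $e$ and $m$.
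\end{lem}

\begin{proof}
For functions with values in $[0,1]$, we have $w_{e,m}(FG)\le w_{e,m}F+w_{e,m}G$. It thus suffices to prove the bound $C(m/a)^{1+c_0}$ for $F=\ov Q(a,b)$ and $m\le a/8$.

Suppose that $\La_m(e)$ meets neither $\partial\La_{a+j}$ nor $\partial\La_{b-j}$. Then it is either disjoint from the annulus between them, or contained in it. In the second case, a modification of the box that preserves $\zeta_{e,m}$ allows every open path to be rerouted inside the box. This preserves the connections between boundary vertices of the annulus, and the winding numbers around the origin. In both cases, $Q(a+j,b-j)$ is unaffected. At most $6m$ values of $j$ remain, so $w_{e,m}F\le6m/a$.

Moreover, $F$ is determined by the clusters of diameter at least $a$. Hence $w_{e,m}F=0$ unless $\La_m(e)\leftrightarrow\partial\La_{a/4}(e)$, an event of probability at most $C(m/a)^{2c_0}$.
\end{proof}

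\subsection{Irrelevance of weak observations}

We can now show that the pinned influence decays at least as fast as the mixing rate of $\phi$, at the level of exponents.

\begin{prop}\label{p.main}
Let $s\in(0,2]$ satisfy $s<2\iota$. There exists $\tau>0$ and, for every $\gamma\in(0,\iota)$, a constant $B<\infty$, such that every scheme satisfying \eqref{e.weak} has
\[
d(m)\le Bm^{-\gamma}\qquad\text{for all }m.
\]
\end{prop}

\begin{proof}
For a dyadic $K\ge64$, set $r_i:=(4K)^i$. Let $p_i$ be the supremum, over finite $S$ and edges $e$ with $t_e>0$, of the probability that the annulus $A(r_i,Kr_i)$ around $e$ is not good. We first bound $d$ in terms of $(p_i)$, then $(p_i)$ in terms of $d$.

\smallskip

\emph{Step 1.} Assume that $p_i\le K^{-4}$ for $i_0\le i<n$. Let $\lambda_i$ equal $C_1\Delta(r_i,Kr_i)$ if the $i$-th annulus is good, and $1$ otherwise. By Proposition~\ref{p.contract} and monotonicity, $D_{e,r_n}\le\prod_{i_0\le i<n}\lambda_i$. By part (2) of Lemma~\ref{l.inputs},
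\[
\E[\lambda_i^2]\le C_1^2\Delta(r_i,Kr_i)^2+K^{-4}\le C\Delta(r_i,r_{i+1})^2.
\]
The $\lambda_i$ are independent given $\omega$, and $\E[\lambda_i^2\mid\omega]$ depends only on the edges of the $i$-th annulus. Repeated use of (M4) gives
\[
d(r_n)\le C_2^n\,\Delta(r_{i_0},r_n),
\]
where $C_2$ does not depend on $K$. Given $\gamma<\iota$, we fix $K=K(\gamma)$ such that $C_2\le(4K)^{(\iota-\gamma)/2}$. The same bound holds with $n$ replaced by any index in $[i_0,n]$. By Theorem~\ref{t.iota} and the monotonicity of $d$, we conclude that
\begin{equation}\label{e.step1}
d(m)\le B(\gamma,i_0)\,m^{-\gamma}\qquad(m\le r_n),
\end{equation}
where $B(\gamma,i_0)\ge1$ depends neither on $n$ nor on the scheme.

\smallskip

\emph{Step 2.} Fix $\gamma_0$ with $s/2<\gamma_0<\min(\iota,1+c_0)$. Let $K$ be arbitrary, and assume that $d(m)\le Bm^{-\gamma_0}$ for $m\le r_n$, with $B\ge1$. Let $T$ be the intersection of $S$ with the $n$-th annulus around $e$. It does not contain $e$, so its total strength is at most $\tau(Kr_n)^s$. For each test function $F$ of this annulus, Lemma~\ref{l.tests} and \eqref{e.crit2}, with all the cutoffs equal to $r_n$, yield
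\[
\Var(\mu_T[F])\le CB^2\tau K^s\,r_n^{s-2\gamma_0}.
\]
Since $\mu_T$ is a conditional law of $\omega$, we have $\E[\mu_T[F]]=\phi[F]$. The number of test functions and the tolerance in the definition of goodness depend only on $K$. Chebyshev's inequality therefore gives
\begin{equation}\label{e.step2}
p_n\le C(K)\,B^2\tau\,r_n^{s-2\gamma_0}.
\end{equation}

\smallskip

\emph{Step 3.} Take $K=K(\gamma_0)$ and $B_0:=B(\gamma_0,0)$, and choose $\tau$ such that $C(K)B_0^2\tau\le K^{-4}$. If $p_i\le K^{-4}$ for all $i<n$, then \eqref{e.step1} and \eqref{e.step2} give $p_n\le K^{-4}$, because $s<2\gamma_0$. The hypothesis is empty for $n=0$. By induction, $d(m)\le B_0m^{-\gamma_0}$ for every $m$.

Now let $\gamma<\iota$ be arbitrary. We keep the same $\tau$, but take $K=K(\gamma)$. Then \eqref{e.step2} holds for every $n$ with $B=B_0$, and its right side tends to $0$. The hypothesis of Step~1 is thus satisfied for some $i_0$ independent of the scheme, and for all $n$. The result follows from \eqref{e.step1}.
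\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.irrelevant}]
Let $\tau$ and $\gamma_0$ be as above. By Theorem~\ref{t.cle} and separability, it suffices to show that
\begin{equation}\label{e.goal}
\Var\big(\E[\Phi(N^{-1}\Gamma)\mid\theta]\big)\to0
\end{equation}
for every $\Phi$ with values in $[0,1]$ which is $1$-Lipschitz for $\mathsf d_0$. The function $\inf_{\Gamma'}\big(\Phi(\Gamma')+\mathsf d_\delta(\cdot,\Gamma')\big)$ lies between $\Phi-\delta$ and $\Phi$. We may therefore assume that $\Phi$ is $1$-Lipschitz for $\mathsf d_\delta$, for some fixed $\delta>0$.

Set $F:=\Phi(N^{-1}\Gamma)$ and $L_e:=N+|x_e|$, and let $M_e$ be the largest dyadic number below $L_e/8$. For $m\le M_e$, the box $N^{-1}\La_{m+1}(e)$ has spherical diameter at most $CmN/L_e^2$. The partition $\zeta_{e,m}$ determines how the strands entering $\La_m(e)$ are paired. A modification that preserves it thus only reroutes loops within the box, and creates or removes loops contained in it. Hence $w_{e,m}F\le CmN/L_e^2$.

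If moreover $m\le\delta N/20$ and $\La_m(e)$ is not connected to $\partial\La_{\delta N/10}(e)$, then all the loops concerned have diameter at most $\delta$ after scaling, and $w_{e,m}F=0$. For every $m\le M_e$, we get
\[
\|w_{e,m}F\|_2\le C_\delta\,\frac{mN}{L_e^2}\Big(\frac mN\Big)^{c_0}\le C_\delta\Big(\frac m{M_e}\Big)^{1+c_0}.
\]
By \eqref{e.weak}, the total strength in $\La_r$ is at most $1+\tau(3r)^s$. Remark~\ref{r.soft}, Proposition~\ref{p.main} and \eqref{e.crit2} now bound the variance in \eqref{e.goal} by
\[
C_\delta\sum_et_e\,L_e^{-2\gamma_0}\le C_\delta\,N^{s-2\gamma_0},
\]
which tends to $0$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{t.exponent}]
As $V_N\le1$, it is enough to show that for every $\gamma\in(0,\iota)$,
\begin{equation}\label{e.upper}
V_N\le C_\gamma\,tN^{2-2\gamma}.
\end{equation}
If $q<2$, we take $s=2$, and choose $t_0$ such that $t\le t_0$ implies \eqref{e.weak} with the constant $\tau$ of Proposition~\ref{p.main}. If $q\ge2$, we take $s=2\gamma<2$. The left side of \eqref{e.weak} is then at most $Ct\min(r,N)^2\le CtN^{2-s}r^s$. So either \eqref{e.weak} holds, or $tN^{2-2\gamma}\ge\tau/C$ and \eqref{e.upper} is trivial.

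We may thus assume that $d(m)\le Bm^{-\gamma}$. We use \eqref{e.crit} with a common cutoff in $(N/2,N]$. By Minkowski's inequality and Lemma~\ref{l.crossing},
\[
V_N^{1/2}\le C\sqrt t\,\Big(N^{1-\gamma}+\sum_{m\le N}m^{1-\gamma}(m/N)^{1/3}\Big).
\]
Since $\gamma<\iota<5/4$, the sum is at most $CN^{1-\gamma}$.
\end{proof}

\subsection{Relevance above the threshold}

For the lower bounds, a single linear statistic of the observations is enough. We estimate its variance by pinning two edges and summing.

\begin{lem}\label{l.lower}
Let $\Sigma_N:=\sum_{r=1}^Nr\Delta(r)^2$. There exists $c>0$ such that for $N\ge4$,
\[
V_N\ge c\,N^2\Delta(N)^2\,\min(t,1/\Sigma_N).
\]
\end{lem}

\begin{proof}
When $S=\emptyset$, every annulus is good, and Proposition~\ref{p.contract} gives $D_{e,m}\le C\Delta(m)$. Let $\La_m(e)$ and $\La_m(f)$ be disjoint, and let $u$ be the mean of $\eta_f$ under $\phi$ given the edges outside $\La_m(f)$. Then $|u-\phi[u]|\le2D_{f,m}$, and $u$ is $\G_{e,m}$-measurable. For the optimal $z$, it follows that
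\[
\Cov_\phi(\eta_e,\eta_f)=\phi\big[(h_{e,m}-z)(u-\phi[u])\big]\le2D_{e,m}D_{f,m}\le C\Delta(m)^2.
\]
Taking $m$ comparable to the distance between $e$ and $f$, we find that $\sum_{e\in\La_{N/2}}\eta_e$ has variance at most $CN^2\Sigma_N$.

Let $Y:=\sum_{e\in\La_{N/2}}\theta_e$. We have $\E[\theta_e\mid\omega]=t\eta_e$ and $\E[\theta_e^2\mid\omega]\le2t$. Using part (5) of Lemma~\ref{l.inputs} for the second inequality, we obtain
\[
\Var(Y)\le CtN^2+Ct^2N^2\Sigma_N,\qquad\Cov(\1_{H_N},Y)\ge ctN^2\Delta(N).
\]
Since $Y$ is a function of $\theta$, the Cauchy--Schwarz inequality gives $V_N\ge\Cov(\1_{H_N},Y)^2/\Var(Y)$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{t.exponent}]
By Theorem~\ref{t.iota}, $N^2\Delta(N)^2=N^{2-2\iota+o(1)}$. Moreover, $\Sigma_N$ is bounded if $q<2$, and equals $N^{2-2\iota+o(1)}$ if $q\ge2$. We insert these estimates in Lemma~\ref{l.lower}.
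\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.relevant}]
The assumption on $t$ implies that $tN^2\Delta(N)^2\to\infty$. By Lemma~\ref{l.lower}, it remains to check that $\Sigma_N\le CN^2\Delta(N)^2$.

If $2<q<4$, choose $\beta\in(\iota,1)$. Theorem~\ref{t.iota} gives $\Delta(r)\le C(N/r)^\beta\Delta(N)$ for $r\le N$, and the bound follows for every $N$. If $q=4$, then $N^{3/4}\Delta(N)\to\infty$, so this sequence reaches a record value for infinitely many $N$. For these $N$, the same inequality holds with $\beta=3/4$.
\end{proof}

\appendix
\section{}\label{a.crossing}

The event $H_N$ is not averaged, so its coefficients call for an estimate on arm events. This appendix is used only for the upper bound in Theorem~\ref{t.exponent}.

Let $\pi_j(r,R)$ be the probability under $\phi$ that $j$ paths, alternately open and dual, join $\La_r$ to $\partial\La_R$ within the upper half-plane. Up to moving the radii and the boundary line by a bounded amount, this is the event that $j-1$ disjoint segments of loops do so. We use the universal three-arm bound
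\begin{equation}\label{e.three}
\pi_3(r,R)\le C(r/R)^2,
\end{equation}
see \cite[Section~3]{dkkmo}. It is a consequence of crossing estimates and translation invariance, and holds in every lattice direction.

\begin{lem}\label{l.two}
We have $\pi_2(r,R)\le C(r/R)^{2/3}$.
\end{lem}

\begin{proof}
Cut the loops along the boundary line, and keep the pieces in the half-plane. Call an endpoint \emph{long} if the arc leaving it travels to distance $R/2$. Fix an interval of the line with dyadic length in $[R,2R)$. The number of its unit subintervals containing a long endpoint is at most one plus the number of its dyadic subintervals with a long endpoint in each half. By \eqref{e.three}, a subinterval of length $\ell$ has this property with probability at most $C(\ell/R)^2$. The expected number is therefore bounded. By translation invariance, a given unit interval contains a long endpoint with probability at most $C/R$.

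Now take a segment from $\partial\La_R$ to $\La_r$, and continue it further. For $\ell\in[r,R/4]$, either it leaves $\La_\ell$ before reaching the line, or it reaches a long endpoint in $\La_\ell$. Hence $\pi_2(r,R)\le C(r/\ell)^2+C\ell/R$. For $R\ge8r$, we choose $\ell=r^{2/3}R^{1/3}$.
\end{proof}

\begin{lem}\label{l.crossing}
For every $m\le N$,
\[
\sum_{e\in\La_N}\|w_{e,m}\1_{H_N}\|_2^2\le Cm^2(m/N)^{2/3}.
\]
\end{lem}

\begin{proof}
Suppose that $w_{e,m}\1_{H_N}\ne0$. Then $\La_m(e)$ meets $\partial\La_N$, since otherwise $H_N$ is $\G_{e,m}$-measurable. Moreover, $H_N$ holds when the box is fully open and fails when it is fully closed. So, within $\La_N$, the box is joined to the left and right sides by open paths, and to the top and bottom sides by dual paths. Some of these paths may be trivial.

Let $y$ be the corner of $\La_N$ nearest to $x_e$, and $\ell:=\max(m,|x_e-y|_\infty)$. If $\ell\ge20m$, the box meets only one side. The other three paths then give three alternating arms in a half-plane, from radius $3m$ to radius $\ell/2$, around a point of that side. If $8\ell<N$, the paths to the two sides not containing $y$ give two arms in a half-plane around $y$, from radius $8\ell$ to radius $N$. The first event depends on the edges within distance $2\ell$ of $y$. By part (3) of Lemma~\ref{l.inputs}, \eqref{e.three} and Lemma~\ref{l.two}, in all cases
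\[
\|w_{e,m}\1_{H_N}\|_2^2\le C(m/\ell)^2(\ell/N)^{2/3}.
\]
At most $C2^jm^2$ of the edges under consideration have $\ell\in[2^jm,2^{j+1}m)$. Their total contribution is at most $C2^{-j/3}m^2(m/N)^{2/3}$, and we sum over $j\ge0$.
\end{proof}

\end{document}
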